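# The Eisenstein-Klingen ideal is the Fitting ideal of the Selmer group

Claude

*Autonomous unpublished manuscript*

## 0 Introduction

A congruence between an Eisenstein series and a cusp form gives an extension of Galois modules, so Eisenstein ideals bound Selmer groups from below. To show that such a bound is exact, one usually passes through a $p$-adic $L$-function, using a class number formula or an Euler system. We prove directly that the bound is exact for the Klingen Eisenstein series on $GSp_4/\mathbf Q$.

Let $p\ge 5$ be a prime, $\mathcal F$ a Hida family of cusp forms of tame level $N$ with coefficients in $\mathbf I$, and $\eta$ a Dirichlet character modulo $Np$. Let $\tilde\eta$ be the cyclotomic deformation of $\eta$, with variable $S$. We assume:

**(Irr)** *The residual representation $\bar\rho$ of $\rho_{\mathcal F}$ is absolutely irreducible.*

Urban [U] attaches two objects to a quotient $A$ of $\mathbf I[[S]]$. The first is the Selmer group $Sel_A$ of $ad^0\rho_{\mathcal F}\otimes\tilde\eta^{-1}$, with Greenberg's condition at $p$ and no condition at the primes dividing $N$. The second is the ideal $Eis_A\subset A$ which measures the congruences between the Klingen Eisenstein series of $(\mathcal F,\tilde\eta)$ and ordinary Siegel cusp forms. His main theorem [U, Theorem 3.5] says that $Eis_A$ divides the characteristic ideal of the dual $Sel_A^*$, away from certain exceptional primes. It was conditional on two properties of the Galois representations of Siegel forms, which have since been proved. He expected much more.

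**Conjecture 0.1** ([U, Conjecture 3.4]) *When there are no exceptional primes, $Eis_A=\mathrm{Fitt}_A(Sel_A^*)$.*

Let $\bar\alpha$ and $\bar\beta$ be the reductions of the subcharacter and of the unramified quotient of $\rho_{\mathcal F}|_{D_p}$, and put $\bar\theta=\bar\alpha/\bar\beta$. Our local hypothesis is:

**(Loc)** *The characters $\bar\theta$, $\bar\eta$ and $\bar\theta\bar\eta$ are non-trivial on $D_p$.*

**Theorem 0.1** *Assume (Irr) and (Loc), and that $\eta$ is even. Take the level of the Siegel forms sufficiently deep at the primes dividing $N$. Then for every quotient $A$ of $\mathbf I[[S]]$,*
$$Eis_A=\mathrm{Fitt}_A(Sel_A^*),$$
*and this ideal is principal.*

Theorem 3.1 is the precise statement. There is no large image or Taylor-Wiles hypothesis, no minimality hypothesis at $N$, and no hypothesis on any Selmer group.

The conditions in Urban's conjecture serve to make the three characters of (Loc) non-trivial on inertia, which is stronger than (Loc). The third is printed in [U] without the factor $\omega^{-1}$ of $\bar\theta|_{I_p}=\epsilon_{\mathcal F}\omega^{-1}$; we follow the use made of it in his proof. The parity condition is necessary (see 5.2). The level at $N$ is left implicit in [U]. We take it deep to match the absence of local conditions in $Sel_A$, and for $N=1$ this is no restriction. We do not treat the cases where (Loc) fails, such as $\eta=1$, and we prove nothing about $p$-adic $L$-functions.

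The inclusion $\mathrm{Fitt}\subset Eis$ belongs to the lattice method of [U], developed in [BC] and [SU]. The opposite inclusion is the new one. Euler systems give upper bounds for these Selmer groups under hypotheses on the image and on the twist [LZ], [KRV]. To compare those bounds with $Eis_A$ one also needs the divisibility of $Eis_A$ by the $p$-adic $L$-function, studied in [U3]. Berger, Brown and Klosin [BBK] study deformation rings for Klingen congruences, assuming among other things that a Selmer group is cyclic. Related questions are treated in [WWE] for $GL_2$ and in [HP] for Yoshida lifts.

We identify the cuspidal Hecke algebra with an explicit ring $\mathcal C$. The deformation ring of $\bar\rho\bar\eta\oplus\bar\rho$ is graded, which is a form of the generalized matrix algebras of [BC]. Its part of weight one gives the dual Selmer group. The ring $\mathcal C$ is a quotient of its part of weight zero, cut out by the expected number of equations in a quiver locus. Hence $\mathrm{Spec}\,\mathcal C$ is highly connected, and it is Cohen-Macaulay if it has the expected dimension.

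It remains to prove that all of $\mathrm{Spec}\,\mathcal C$ is automorphic. The theorems of [Th1] and [ANT] do not apply, because the duality exchanges our two residual constituents. We use their method, which goes back to Skinner and Wiles [SW] (see also [DT]): connectedness, and patching at primes of dimension one. We change the base field at each step as in [ANT], use ultraproducts as in [Pa] and [NT], and use Taylor's argument [Ta] at the bad places.

## Contents

1. Graded local rings
2. The Eisenstein-Klingen ideal
3. Galois representations
4. Automorphy over CM fields
5. Proof of Theorem 3.1

## 1 Graded local rings

Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbf Q_p$, with uniformizer $\varpi$ and residue field $\mathbf F$. We enlarge it whenever necessary. The ideal generated by the $j\times j$ minors of a matrix is written $I_j$.

### 1.1 The generic case

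Fix $n,m\ge1$ and $n',m',k\ge0$, and put $\kappa=\max(2k-1,0)$. Consider matrices of the following sizes:
$$Z:n\times m,\quad M:n'\times n,\quad M':m\times m',\quad B:k\times n,\quad B':m\times k,\quad x:k\times1,\quad x':1\times k.$$
Define
$$\mathfrak e=I_2(Z)+I_1(MZ)+I_1(ZM')+I_1(BZB'-xx')+I_2\begin{pmatrix}x&BZ\end{pmatrix}+I_2\begin{pmatrix}x'\\ ZB'\end{pmatrix},$$
$$\mathfrak d=I_n(M)+I_{n+1}\begin{pmatrix}0&M\\ x&B\end{pmatrix}+I_m(M')+I_{m+1}\begin{pmatrix}0&x'\\ M'&B'\end{pmatrix}.$$

**Lemma 1.1** *Let $\mathcal A$ be the quotient by $\mathfrak e+\mathfrak d$ of the polynomial ring over $\mathcal O$ in the entries of these matrices. It is a normal Cohen-Macaulay domain, flat over $\mathcal O$, of codimension $(n-1)(m-1)+n'+m'+\kappa$.*

**Proof:** We first work over an algebraically closed field $K$. Consider sequences
$$K^{m'}\xrightarrow{i}K^{m'+k}\xrightarrow{(\tilde M'\ \tilde B')}K^{1+m}\xrightarrow{\tilde Z}K^{1+n}\xrightarrow{\binom{\tilde M}{\tilde B}}K^{n'+k}\xrightarrow{\pi}K^{n'}.$$
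Here is one such sequence. Take $i$ and $\pi$ to be the standard inclusion and projection, $\tilde Z$ of rank $2$, and a line $\ell$ in its image. Take the other maps general subject to
$$\tilde M\tilde Z=0,\qquad \tilde Z\tilde M'=0,\qquad \tilde B\ell=0,\qquad \mathrm{im}\,\tilde Z\tilde B'\subset\ell .$$
By Lakshmibai and Magyar [LM, §2.2], the minors which say that each composite has at most the rank it has in this example define an open subscheme of a Schubert variety. This scheme is integral, normal and Cohen-Macaulay.

The open part where $i$ and $\pi$ have full rank is a locally trivial bundle over a smooth base. Its fibre $Y$, where $i$ and $\pi$ are standard, therefore has the same properties. The equations of $Y$ are
$$\mathrm{rk}\,\tilde Z\le2,\quad \tilde M\tilde Z=0,\quad \tilde Z\tilde M'=0,\quad \tilde B\tilde Z\tilde B'=0,\quad \mathrm{rk}\,\tilde B\tilde Z\le1,\quad \mathrm{rk}\,\tilde Z\tilde B'\le1,$$
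$$\mathrm{rk}\,\tilde M\le n-1,\quad \mathrm{rk}\binom{\tilde M}{\tilde B}\le n,\quad \mathrm{rk}\,\tilde M'\le m-1,\quad \mathrm{rk}(\tilde M'\ \tilde B')\le m.$$
Counting parameters where $\tilde Z$ has rank $2$ gives the codimension $(n-1)(m-1)+2n'+2m'+\kappa$.

Where the upper left entry of $\tilde Z$ is invertible, row and column operations identify $Y$ with the product of a smooth variety and the slice $\tilde Z=\mathrm{diag}(-1,Z)$. On this slice the equations force the first column of $\tilde M$ and the first row of $\tilde M'$ to vanish. Writing $\tilde B=(x\ B)$ and $\tilde B'=\binom{x'}{B'}$, we see that the slice is $\mathrm{Spec}(\mathcal A\otimes K)$.

Thus both fibres of $\mathcal A$ are integral, normal and Cohen-Macaulay, of the stated codimension. The closure of the generic fibre contains the zero section, so by dimension it contains the special fibre. As the latter is reduced, the $\mathcal O$-torsion of $\mathcal A$ lies in $\varpi\mathcal A$, and hence is zero. The lemma follows. ∎

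### 1.2 Application to graded rings

A *graded local ring* is a complete noetherian local $\mathcal O$-algebra $R$ with residue field $\mathbf F$ and compatible $\mathbf Z$-gradings on the rings $R/\mathfrak m^j$. Write $R_i$ for its part of weight $i$. It is a finite module over the complete local ring $R_0$. Put
$$X(R)=\mathrm{Supp}\,R_1\cap\mathrm{Supp}\,R_{-1}\subset\mathrm{Spec}\,R_0 .$$

Let $P=\mathcal O[[t,b,b']]$, where $t$ consists of $a$ variables of weight $0$, $b$ is a column of $n$ variables of weight $1$, and $b'$ is a row of $m$ variables of weight $-1$. With $Z=bb'$ we have $P_0=\mathcal O[[t,Z]]/I_2(Z)$. A *presentation* of $R$ expresses it as the quotient of $P$ by $a'$ elements of $P_0$ and by
$$I_1(Mb)+I_1(b'M')+I_2\begin{pmatrix}x&Bb\\ {}^t(b'B')&{}^tx'\end{pmatrix},$$
where the matrices have the sizes of 1.1 and entries in $P_0$. Given a presentation, set
$$\mathcal C=R_0/\mathfrak d,\qquad e=(a-a')+(n-n')+(m-m')-\kappa .$$
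We allow $n=0$ or $m=0$, in which case $\mathcal C=0$.

**Theorem 1.1**

*(i) The set $\mathrm{Spec}\,\mathcal C$ is $X(R)$. It contains every prime which does not contain $R_1R_{-1}$.*

*(ii) Its irreducible components have dimension at least $e$. If they are divided into two non-empty classes, some component of the first meets some component of the second in dimension at least $e-1$.*

*(iii) If $\dim\mathcal C\le e$, then $\mathcal C$ is Cohen-Macaulay.*

*(iv) If $\lambda:R_0\to A$ kills $Z$ and $x$, then $R_1\otimes_{R_0}A$ has $n$ generators and relation matrix $\lambda(M)$.*

**Proof:** Taking parts of weight $0$, we find that $R_0$ is the quotient of $\mathcal O[[t,Z]]$ by $\mathfrak e$ and $a'$ further elements. Taking parts of weight $1$, we find that $R_1/I_1(Z)R_1$ is generated over $R_0/I_1(Z)$ by $b$, with the relations $Mb=0$ and $x\wedge Bb=0$. This gives (iv).

Over a field, the first two terms of $\mathfrak d$ vanish exactly when these linear equations have a solution $b\ne0$. The last two terms have the same meaning for $b'$. This proves (i) at points where $Z=0$. At a point where $Z\neq0$, a non-zero column and a non-zero row of $Z$ are solutions, and the point lies in both supports. This proves (i).

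Suppose $\mathcal C\neq0$. Let $\hat{\mathcal A}$ be the completion of $\mathcal A$ at the image of the closed point of $\mathcal C$. By Lemma 1.1 and excellence, it is a Cohen-Macaulay domain. The ring $\mathcal C$ is obtained from $\hat{\mathcal A}[[t]]$ by imposing $a'$ equations, and one more for each entry of $M,M',B,B',x,x'$, which sets the generic entry equal to the given one. The dimension minus the number of equations is
$$1+a+nm-(n-1)(m-1)-n'-m'-\kappa-a'=e.$$
This gives (iii) and the first part of (ii). The second part is Grothendieck's theorem [SGA2, XIII, 2.1]: the quotient of a complete local domain of dimension $d$ by $j$ elements is connected in dimension $d-j-1$. ∎

## 2 The Eisenstein-Klingen ideal

### 2.1 Notation

From now on (Irr) and (Loc) hold and $\eta$ is even. Let $\chi$ be the $p$-adic cyclotomic character and $\omega$ its reduction. We write $[\ ]$ for the Teichmüller lift of a character and $\langle\ \rangle$ for its pro-$p$ part.

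Let $\bar r=\bar\rho\bar\eta\oplus\bar\rho$. We place the first block on the coordinates $1,3$ and the second on the coordinates $2,4$, so that $\bar r|_{D_p}$ is upper triangular with diagonal
$$(\bar\xi_1,\bar\xi_2,\bar\xi_3,\bar\xi_4)=(\bar\alpha\bar\eta,\ \bar\alpha,\ \bar\beta\bar\eta,\ \bar\beta).$$
It preserves an antidiagonal alternating form $\bar J$, with odd multiplier $\bar\nu=\bar\eta\det\bar\rho$.

By (Loc), each of $\bar\xi_1$ and $\bar\xi_4$ occurs only once in this list. In particular the two blocks are not isomorphic. They are exchanged by the duality. We may have $\bar\xi_2=\bar\xi_3$, and we call this the *degenerate case*.

### 2.2 The ordinary Hecke algebra

We use two known facts. See [We], [U2], [Mo, §3] and [GeT] for the first, and [GaT] for the second.

**(S1)** Let $\pi$ be a cuspidal representation of $GSp_4/\mathbf Q$, cohomological of regular weight $m_1>m_2>0$. Its Galois representation $r_\pi$ is pure, and symplectic with odd multiplier. The representation $\pi$ is $p$-ordinary if and only if $r_\pi|_{D_p}$ is triangular with diagonal $(\xi_1,\dots,\xi_4)$, where $\xi_4$ is unramified and $\xi_i=\chi^{h_i}$ on an open subgroup of $I_p$, with
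$$(h_1,h_2,h_3,h_4)=(m_1+m_2+3,\ m_1+2,\ m_2+1,\ 0).$$
The unramified Hecke eigenvalues correspond to the characteristic polynomials and multipliers of Frobenius elements. The eigenvalues of the diamond operators and of the two operators at $p$ correspond to values of the $\xi_i$.

**(S2)** Let $r$ be irreducible, symplectic with odd multiplier, and attached to a regular algebraic cuspidal representation of $GL_4/\mathbf Q$. Then $r=r_\pi$ for a generic cohomological cuspidal $\pi$, whose local parameters are those given by $r$.

Let $U$ be a tame level which is maximal outside $N$. Consider the $p$-ordinary $\pi$ of regular weight and tame level $U$ whose Galois representation, multiplier and characters $\xi_i$ reduce to $\bar r$, $\bar\nu$ and the $\bar\xi_i$. Let $\mathbf T$ be the closed subalgebra of $\prod_\pi\bar{\mathbf Z}_p$ generated over $\mathcal O$ by the Hecke operators outside $N$, including the diamond operators and the operators at $p$. It is an algebra over the two-variable Iwasawa algebra $\Lambda$, which records $\langle\xi_2\rangle$ and $\langle\xi_3\rangle$ on $I_p$.

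### 2.3 The Eisenstein-Klingen character

The representation $\rho_{\mathcal F}\tilde\eta\oplus\rho_{\mathcal F}$, with multiplier $\tilde\eta\det\rho_{\mathcal F}$ and the ordering of 2.1, defines a character $\lambda$ of the abstract Hecke algebra with values in $\mathbf I[[S]]$. For a quotient $A$ of $\mathbf I[[S]]$, put
$$Eis_A=\ker\Big(A\longrightarrow(\mathbf T\otimes_\Lambda A)\big/\big(t\otimes1-1\otimes\lambda(t)\big)_t\Big).$$
In 5.2 we compare this with the definition in [U], which uses the cohomological Hecke algebra of [TU].

## 3 Galois representations

### 3.1 The deformation rings

Fix an imaginary quadratic field $K_0$ in which $p$ splits and some prime not dividing $Np$ ramifies. Let $\delta$ be its character and $c$ a complex conjugation. Since $\bar\nu\omega^3$ is even, class field theory gives a character $\psi$ of $G_{K_0}$ of finite order with $\psi\psi^c=[\bar\nu\omega^3]^{-1}$.

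We treat two cases together.

* **Symplectic case.** Here $L=L^+=\mathbf Q$ and $g^c$ means $g$. Forms are alternating, $\nu$ is any lift of $\bar\nu$, and $\Sigma$ is the set of primes dividing $Np$.
* **Unitary case.** Here $L=L^+K_0$, with $L^+$ totally real and unramified at $p$. We require that $\bar\rho|_{G_L}$ be absolutely irreducible and that distinct $\bar\xi_i$ remain distinct at the places above $p$. We replace $\bar r$, $\bar\xi_i$, $\bar J$ by $\bar r|_{G_L}\otimes\bar\psi$, $\bar\xi_i\bar\psi$, ${}^t\bar r(c)\bar J$. Forms are symmetric and $\nu=\chi^{-3}$. The finite set $\Sigma$ contains the places above $Np$ and those ramified in $K_0$ or $\psi$.

For a place $v\mid p$ of $L^+$, we take $D_v\subset G_L$ above the prime of $K_0$ determined by $D_p$.

The ring $\mathcal O[[G_L]]$ maps onto $M_2(\mathbf F)\times M_2(\mathbf F)$. Lift the matrix units $E_{ij}$ ($i\equiv j\bmod2$) to matrix units $e_{ij}\in\mathcal O[[G_L]]$. A *lifting* is a pair $(r,J)$ lifting $(\bar r,\bar J)$ such that:

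1. $r$ is unramified outside $\Sigma$, and ${}^tr(g^c)Jr(g)=\nu(g)J$.
2. For $v\mid p$ there is a $D_v$-stable flag whose graded pieces lift $\bar\xi_1,\dots,\bar\xi_4$. In the degenerate case we only ask for pieces lifting $\bar\xi_1,\ \bar\xi_2\oplus\bar\xi_3,\ \bar\xi_4$.
3. $r(e_{ij})=E_{ij}$, and one chosen unit entry of $J$ has a fixed value in $\mathcal O$.

The flag is unique, and in the symplectic case it is therefore self-dual. Condition 3 is only a normalization. It is achieved by conjugating by $\sum_iE_{ii_0}r(e_{i_0i})$, where $i_0\in\{1,2\}$ and $i_0\equiv i$, and then scaling $J$.

Let $R'$ represent the liftings. We obtain a ring $R=R_L$ from $R'$ by two further conditions.

4. In the symplectic case, the last character $\xi_4$ is unramified.
5. In the degenerate case, let $\tau_v$ be the middle piece. We add a character $\xi_{v,2}$ lifting $\bar\xi_2$, and require the vanishing of all $2\times2$ minors formed from the rows of the matrices $\tau_v(g)-\xi_{v,2}(g)$, $g\in D_v$. We put $\xi_{v,3}=\det\tau_v/\xi_{v,2}$.

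The characters $\xi_{v,i}$ make $R$ an algebra over a weight algebra $\Lambda_L$. This is $\Lambda$ in the symplectic case, and $\mathcal O[[\prod_{v\mid p}(1+p\mathcal O_{L^+_v})^4]]$ in the unitary case.

Conjugation by $\mathrm{diag}(1,u,1,u)$, followed by a scaling of $J$, makes $R$ a graded local ring. The entry $r(g)_{ij}$ has weight $1$ if $i$ is even and $j$ is odd, weight $-1$ in the opposite case, and weight $0$ otherwise.

**Lemma 3.1**

*(i) The ring $R_0$ is topologically generated by the traces of $r$ and the values of the $\xi_{v,i}$. The $R_0$-module $R_{\pm1}$ is generated by the entries of $r$ of weight $\pm1$.*

*(ii) A point $y$ of $\mathrm{Spec}\,R_0$ carries a semisimple representation $r_y$. If $R_1R_{-1}$ vanishes at $y$, then $r_y$ is a sum of lifts of the two blocks. Otherwise $r_y$ is absolutely irreducible, and $(r,J)$ with its flags descends to the local ring at $y$. If moreover $\xi_{v,2}\neq\xi_{v,3}$ at $y$, there is a full flag over this local ring with characters $\xi_{v,i}$.*

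*(iii) Let $(r,J)$ satisfy condition 1 over $\bar{\mathbf Q}_p$, with $J$ non-degenerate of the right symmetry and with semisimplified reduction $\bar r$. Suppose that $r|_{D_v}$ is triangular with diagonal lifting $(\bar\xi_i)$ for each $v\mid p$, and that condition 4 holds. Then $r$ defines a point of $R_0$.*

**Proof:** A form with the right symmetry which is preserved by $\bar r$ is a multiple of $\bar J$. Hence a tangent vector along which $r$ and the $\xi_{v,i}$ are constant is zero. So $R$ is topologically generated by the entries of $r$ and the values of the $\xi_{v,i}$. An entry of weight $0$, and a product of entries of weights $1$ and $-1$, are traces:
$$r(g)_{ij}=\mathrm{tr}\,r(ge_{ji}),\qquad r(g)_{ij}\,r(h)_{kl}=\mathrm{tr}\,r(e_{li}\,g\,e_{jk}\,h).$$
This proves (i).

If $R_1R_{-1}$ vanishes at $y$, extend $y$ by zero on the non-zero weights. Otherwise choose $b\in R_1$ and $b'\in R_{-1}$ with $bb'$ invertible at $y$. The universal object is defined over $\bigoplus R_i$, and
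$$\Big(\bigoplus R_i\Big)[1/bb']=R_0[1/bb'][b'^{\pm1}].$$
Setting $b'=1$ gives the descent. Both off-diagonal blocks of $r_y$ are then non-zero, so $r_y$ is absolutely irreducible. In the degenerate case, if $\xi_{v,2}\neq\xi_{v,3}$ at $y$, one of the matrices in condition 5 has a unit entry. Their common kernel is then a line, which completes the flag. This proves (ii).

For (iii), choose a basis with $r(e_{ij})=E_{ij}$. By the two trace formulas, $r$ becomes integral with reduction $\bar r$ after conjugation by a suitable $\mathrm{diag}(1,u,1,u)$. A primitive multiple of $J$ reduces to a multiple of $\bar J$. The flags of condition 2 reduce to the residual ones, by uniqueness. ∎

We call a point *irreducible* if $r_y$ is absolutely irreducible.

Let $L'/L$ be Galois, with $L'$ in the unitary case. Restriction and normalization give a graded homomorphism $R_{L'}\to R_L$. When $L=\mathbf Q$, restriction is understood to mean
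$$r\longmapsto r^\dagger=r|_{G_{L'}}\otimes\psi\,\langle\nu\chi^3\rangle^{-1/2},\qquad J\longmapsto{}^tr(c)J .$$

**Lemma 3.2** *Restriction maps $X(R_L)$ into $X(R_{L'})$, and irreducible points to irreducible points. A closed subset of $\mathrm{Spec}\,R_{L,0}$ which maps into a closed subset finite over $\Lambda_{L'}$ is finite over $\Lambda_L$.*

**Proof:** The tangent spaces of weight $\pm1$ embed in the groups $\mathrm{Ext}^1$ between the two blocks. Restriction is injective on these groups, because there is no non-zero $G_{L'}$-homomorphism between the blocks. By Nakayama's lemma, $R_{L',\pm1}$ generates $R_{L,\pm1}$. This gives the first assertion.

For the second, it suffices to show that a point $y$ of the subset above the closed point of $\Lambda_L$ is closed. Its image is the closed point of $R_{L',0}$. If $L=\mathbf Q$, the twisting character has finite order at $y$. Hence the eigenvalues of all $r_y(g)$ are roots of unity of bounded order. By Lemma 3.1(i), the ring $R_{L,0}/y$ is finite. ∎

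### 3.2 Generators and relations

**Proposition 3.1** *The ring $R_{\mathbf Q}$ has a presentation with $e=3$ and $n'=n$. In it $(k,m-m')$ is $(2,2)$ in the degenerate case and $(0,1)$ otherwise. In the unitary case, if $p$ is inert in $L^+$, then $R_L$ has a presentation with $e=4[L^+:\mathbf Q]+1$.*

**Proof:** A pair $(r,J)$ is, up to conjugacy, a homomorphism from $G_{L^+,\Sigma}$ to $GSp_4$ or to the group $\mathcal G_4$ of [CHT, §2.1]. Let $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$ be $\mathfrak{gsp}_4$ or $\mathfrak{gl}_4$ accordingly. Let $\mathfrak p\subset\mathfrak g$ be the stabilizer of the flag at the unique place $v\mid p$. Write $H^j$ for the cohomology of
$$\mathrm{Cone}\big(C^\bullet(G_{L^+,\Sigma},\mathfrak g)\to C^\bullet(D_v,\mathfrak g/\mathfrak p)\big)[-1].$$

The tangent space of $R'$ is $H^1$. Indeed, the conjugations that preserve condition 3 act trivially on liftings to the dual numbers. The obstruction to lifting a representation together with its flag lies in $H^2$.

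Take a minimal graded surjection $P\to R'$, with kernel $\mathfrak J$. The obstruction map $(\mathfrak J/\mathfrak m\mathfrak J)^\vee\to H^2$ is injective by Mazur's argument: a vanishing obstruction would give a lifting, and hence a section of the corresponding small extension of $R'$, contrary to minimality. This map commutes with extension of $\mathbf F$ and with conjugation by $\mathrm{diag}(1,u,1,u)$, so it is graded. Thus $R'$ has $h^1_i$ generators and $h^2_i$ relations of weight $i$, where $h^j_i$ is the dimension of $H^j$ for $\mathfrak g_i$. Some of the relations may be zero.

We claim that $H^3=0$. If $\Sigma$ contains a place prime to $p$, this follows from the Poitou-Tate sequence. Otherwise $L=\mathbf Q$ and $N=1$, and $H^3$ is dual to the space of invariants of $\mathfrak g(1)$ in the nilradical of $\mathfrak p$. A non-zero homogeneous invariant induces an isomorphism from one block to a twist of a block. For a strictly upper triangular matrix this forces the weight to be $-1$ and the $(1,2)$ entry to be non-zero. Then $\bar\eta\omega$ is trivial on $D_p$. This is impossible for an odd character unramified outside $p$.

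The Euler characteristic formulas now give
$$h^1_i-h^2_i=h^0_i+[L^+:\mathbf Q]\dim(\mathfrak p\cap\mathfrak g_i)-\sum_{w\mid\infty}\dim\mathfrak g_i^{c_w}.$$
For $\mathbf Q$ we have $\mathfrak g_0=ad\,\bar\rho\oplus\mathbf F$ and $\mathfrak g_{\pm1}=ad^0\bar\rho\otimes\bar\eta^{\mp1}$. The differences are therefore
$$2+4-3=3\quad(i=0),\qquad 1-1=0\quad(i=1),\qquad 2-1=1\quad(i=-1).$$
The last becomes $2$ in the degenerate case. Condition 4 is one more equation of weight $0$. In the unitary case, with $f=[L^+:\mathbf Q]$, the sum of the differences is $1+f(\dim\mathfrak p-6)$. This is $4f+1$, or $5f+1$ in the degenerate case.

It remains to impose condition 5. After a twist by $[\bar\xi_2]^{-1}$, both $\tau_v$ and $\xi_{v,2}$ factor through the maximal pro-$p$ quotient of $D_v$. This group is free on $k=[L^+:\mathbf Q]+1$ generators $g_j$. We add the $k$ variables $\xi_{v,2}(g_j)$ of weight $0$. The rows of the matrices $\tau_v(g_j)-\xi_{v,2}(g_j)$ span all the other rows, and they form a $2k\times2$ matrix of the shape in 1.2, with
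$$x_j=\tau_v(g_j)_{22}-\xi_{v,2}(g_j).$$
Here $\tau_v$ is indexed by the coordinates $2,3$. The effect on $e$ is $k-(2k-1)=-[L^+:\mathbf Q]$, as required. ∎

From now on $\mathcal C$, $\mathfrak d$ and the square matrix $M$ refer to this presentation of $R_{\mathbf Q}$.

### 3.3 The Selmer groups

Let $W=ad^0\rho_{\mathcal F}\otimes\tilde\eta^{-1}$, and let $F^+W$ be the line of nilpotent endomorphisms which preserve the ordinary filtration. Writing $A^*$ for the Pontryagin dual, we put
$$Sel_A=\ker\big(H^1(G_{\mathbf Q,\Sigma},W\otimes A^*)\to H^1(I_p,(W/F^+W)\otimes A^*)\big).$$
The representation of 2.3 defines a homomorphism $\lambda:R_{\mathbf Q}\to A$ which kills the non-zero weights. It also kills $x$.

**Proposition 3.2** *There is an isomorphism $Sel_A^*\cong R_{\mathbf Q,1}\otimes_{R_{\mathbf Q,0}}A$, and*
$$\mathrm{Fitt}_A(Sel_A^*)=\lambda(\det M)A=\lambda(\mathfrak d)A .$$

**Proof:** Let $Y$ be a finite $A$-module. By Theorem 1.1(iv), $\mathrm{Hom}_A(R_{\mathbf Q,1}\otimes A,Y)$ is the set of $b\in Y^n$ with $\lambda(M)b=0$. These are the lifts of $\lambda$ to the square-zero extension $A\oplus Y$ which move only the variables of weight $1$.

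Such lifts are the symplectic extensions of $\rho_{\mathcal F}\tilde\eta$ by $\rho_{\mathcal F}\otimes Y$ which admit a flag at $p$. The part of weight $1$ of $(\mathfrak g,\mathfrak p)$ at this point is $(W,F^+W)$, in the degenerate case too. So they are classified by $H^1$ of the cone of 3.2 formed with $W\otimes Y$.

The constituents of $(W/F^+W)\otimes Y$ are $\bar\eta^{-1}$ and $(\bar\theta\bar\eta)^{-1}$, so this module has no $D_p$-invariants. Hence $H^1$ of the cone is the kernel of restriction to $H^1(D_p,(W/F^+W)\otimes Y)$, and the latter group injects into the cohomology of $I_p$. Letting $Y$ run over the finite submodules of $A^*$ gives the isomorphism and the Fitting ideal.

Finally, the first term of $\mathfrak d$ is $(\det M)$, and the second lies in $I_1(x)$. The last two are zero, since $m'<m$ and $m'+k\le m$. ∎

We can now state the main result precisely.

**Theorem 3.1** *Let $p\ge5$, let $\eta$ be even, and assume (Irr) and (Loc).*

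*(i) For every tame level $U$ and every quotient $A$ of $\mathbf I[[S]]$, we have $\mathrm{Fitt}_A(Sel_A^*)\subset Eis_A$.*

*(ii) There is a tame level $U_0$, maximal outside $N$, with the following property. For $U\subset U_0$, the algebra $\mathbf T$ is isomorphic to $\mathcal C$ and is finite free over $\Lambda$, and for every $A$,*
$$Eis_A=\mathrm{Fitt}_A(Sel_A^*)=\lambda(\det M)A .$$

*(iii) The element $\lambda(\det M)$ is non-zero at each point where $\mathcal F$ has an integral weight $w$ and $\tilde\eta$ is $\chi^l$ times a character of finite order, with $2\le l\le w-2$.*

## 4 Automorphy over CM fields

A point $y:R_{L,0}\to\bar{\mathbf Q}_p$ is *arithmetic* if, for each $v\mid p$, the characters $\xi_{v,i}$ are given on the units near $1$ by $u\mapsto\prod_\tau\tau(u)^{h_{\tau,i}}$, with integers
$$h_{\tau,1}>h_{\tau,2}>h_{\tau,3}>h_{\tau,4},\qquad h_{\tau,1}-h_{\tau,2}\ge2 .$$
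Class field theory is normalized so that $\chi$ is the norm on units. In the unitary case, the point is *automorphic* if $r_y$ is attached to a regular algebraic, conjugate self-dual, cuspidal representation of $GL_4/L$. Automorphy passes up and down a solvable extension over which the representation stays irreducible [BLGGT, Lemma 2.2.2].

### 4.1 A first automorphic point

**Lemma 4.1** *There is a $p$-ordinary cuspidal eigenform $g_2$ of some weight $k_2\ge3$, without complex multiplication, such that $\bar\rho_{g_2}^{ss}=1\oplus\bar\eta\delta$ and $a_p(g_2)\equiv1$.*

**Proof:** Choose $k_2\ge3$ so that $\phi=[\bar\eta\delta\omega^{1-k_2}]$ has conductor $N'$ prime to $p$. Then $\phi(-1)=(-1)^{k_2}$. Let $G$ be the Eisenstein series with coefficients $\sum_{d\mid j}\phi(d)d^{k_2-1}$. Take a prime $\ell\equiv1$ modulo $N'$ and modulo a high power of $p$.

At each cusp, the constant term of $G(z)-G(\ell z)$ is either $0$ or $1-\ell^{-k_2}$ times that of $G$. So this form reduces to a non-zero cuspidal eigenform modulo $\varpi$. Cusp forms of this weight and level lift to characteristic $0$, and the Deligne-Serre lemma gives $g_2$.

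If $g_2$ had complex multiplication, the character of its CM field would be $\bar\eta\delta$, and $p$ would split in that field. This contradicts (Loc). ∎

Let $g_1$ be a member of $\mathcal F$ of weight $k_1>k_2$, with $k_1+k_2$ odd. The representation $r_0=\rho_{g_1}\otimes\rho_{g_2}$ is orthogonal with even multiplier. So the twist $r_0^\dagger$, defined as in 3.1, preserves a symmetric form.

Since $\delta$ is trivial on $G_{K_0}$, the reduction of $r_0^\dagger$ is the unitary $\bar r$. At $p$, the characters of $r_0$ have exponents
$$k_1+k_2-2,\quad k_1-1,\quad k_2-1,\quad 0,$$
and they reduce to $\bar\alpha\bar\eta,\bar\alpha,\bar\beta\bar\eta,\bar\beta$ in this order.

For every $L$ as in 3.1, $r_0|_{G_L}$ is irreducible. Indeed $\rho_{g_1}$ and $ad^0\rho_{g_2}$ are irreducible on $G_L$, and the two adjoint representations have different Hodge-Tate weights. By Ramakrishnan [Ra, Theorem M], $r_0$ comes from a cuspidal representation of $GL_4/\mathbf Q$.

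Let $\Sigma$ now be the set of primes which divide $Np$ or ramify in $K_0$, $\psi$ or $g_2$, and let $s=|\Sigma|$. Choose a prime $f>8s+2$ which exceeds the order of the image of $\bar r$. By the Grunwald-Wang theorem there is a cyclic field $F^+$ of degree $f$ in which every prime of $\Sigma$ is inert. Put $F=F^+K_0$.

Proposition 3.1 applies to $R_F$, with $e=4f+1=\dim\Lambda_F$. By Lemma 3.1, $r_0^\dagger$ defines an irreducible, arithmetic, automorphic point $y_0\in X(R_F)$.

We call $L=L^+K_0$ *admissible* if:

* $L^+/F^+$ is totally real, Galois and solvable, and the place above $p$ splits completely in it;
* $\bar\rho|_{G_L}$ is absolutely irreducible;
* each place $v$ in the set $\Sigma'$ of places of $L^+$ above $\Sigma\setminus\{p\}$ splits in $L$, has norm $q_v\equiv1\bmod p$, and has $\bar r|_{D_v}$ trivial;
* for $v\in\Sigma'$, the group $I_v$ acts unipotently in $r_y$ for every $y\in\mathrm{Spec}\,R_{F,0}$.

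The last condition holds after a fixed local extension. Indeed, once $\bar r|_{D_v}$ is trivial, inertia acts through its tame pro-$p$ quotient, with eigenvalues of order dividing $q_v^{12}-1$. Admissible fields therefore exist, with arbitrarily large completions above $\Sigma\setminus\{p\}$ [CHT, Lemma 4.1.2].

### 4.2 Hida theory on a definite unitary group

Let $L$ be admissible. Then $L/L^+$ is unramified at all finite places. There is a unitary group in four variables for $L/L^+$ which is compact at infinity and quasi-split at all finite places.

Let $\zeta$ be either $1=(1,1,1,1)$ or a quadruple of distinct $p$-th roots of unity. Let $Q$ be a finite set of places outside $\Sigma$, split in $L$, with $q_v\equiv1\bmod p$. Let $\Delta_Q$ be the maximal $p$-quotient of $\prod_{v\in Q}(k(v)^\times)^4$.

We consider ordinary forms with coefficients in $\mathcal O[1/p]/\mathcal O$ and infinite level at $p$. At $\Sigma'$ they have Iwahori level, with the character defined by $\zeta$. At $Q$ the level is the kernel of the map from the Iwahori subgroups to $\Delta_Q$. Elsewhere it is hyperspecial. Let $H(\zeta,Q)$ be the dual of this space, localized at the maximal ideal defined by $\bar r$ and the $\bar\xi_i$.

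We use the following known facts. See [Ge, §2], [Th1, §4] and [NT, §4] for the first two, and [La] and [BLGGT, §2.1] for the third.

**(U1)** $H(\zeta,Q)$ is finite free over $\Lambda_L[\Delta_Q]$. Its $\Delta_Q$-coinvariants give the module with Iwahori level at $Q$. Its reduction modulo $\varpi$ does not depend on $\zeta$.

**(U2)** The algebra generated over $\Lambda_L$ by the Hecke operators at $p$ and at the split unramified places is reduced. Its points of arithmetic weight are dense. They are the eigensystems of the ordinary automorphic representations of that weight and level.

**(U3)** Such a representation has a base change to $GL_4/L$, which is a sum of conjugate self-dual discrete representations. Conversely, a regular algebraic, conjugate self-dual, cuspidal representation which is unramified at the inert places descends to the unitary group. Its Galois representation is pure, preserves a symmetric form, and is compatible with the local correspondence. The cuspidal representation is ordinary if and only if its Galois representation is.

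No auxiliary place is needed for the freeness in (U1). An element of order $p$ of the unitary group would force $p=5$ and have characteristic polynomial $(X^5-1)/(X-1)$. It could not be triangular modulo $p^2$.

At an arithmetic point the base change has a single summand, since neither block of $\bar r$ is conjugate self-dual. This summand is cuspidal, since otherwise the Mœglin-Waldspurger classification would give $h_{\tau,1}-h_{\tau,2}=1$. By Lemma 3.1, the algebra in (U2) is therefore a quotient of $R_{L,Q,0}$, where $R_{L,Q}$ allows ramification at $\Sigma\cup Q$.

Let $\mathbf T_L$ be this algebra for $H(1,\emptyset)$. Its arithmetic points are exactly the arithmetic automorphic points of $R_{L,0}$ at which the inertia groups at $\Sigma'$ act unipotently. Put $G'=G_{L(\mu_{p^\infty})}$.

**Lemma 4.2** *Let $y$ be an irreducible point of $R_{L,0}$ at which the ratios $\xi_{v,i}/\xi_{v,j}$ ($i\neq j$) have infinite order. Then $r_y|_{G'}$ is absolutely irreducible.*

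**Proof:** Otherwise the abelian group $G_L/G'$ has an eigenvector among the $G'$-endomorphisms of trace zero. This gives $r_y\cong r_y\otimes\phi$ with $\phi\ne1$ and $\phi^4=1$. Since $D_v$ maps onto $G_L/G'$, we get $\xi_{v,1}\phi=\xi_{v,j}$ for some $j\ne1$, a contradiction. ∎

**Lemma 4.3** *Let $y$ be an irreducible arithmetic point of $\mathbf T_L$. Then $R_{L,0}$ is unramified over $\Lambda_L$ at $y$, and $R_{L,0}\to\mathbf T_L$ is an isomorphism locally at $y$.*

**Proof:** By Lemma 3.1(ii), a relative tangent vector gives a first-order deformation of $(r_y,J)$ with full flags, whose characters are constant on inertia. By the ordering of the exponents, this deformation is de Rham. Its class lies in $H^1_g(L^+,ad\,r_y)$, which equals $H^1_f(L^+,ad\,r_y)$ because the local components of a cuspidal representation are generic.

Thorne [Th2] proves that this group vanishes for a regular algebraic polarizable cuspidal representation whose Galois representation is irreducible on $G'$. His theorem applies by Lemma 4.2. So the traces and the $\xi_{v,i}$ are constant, and the tangent vector is zero.

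After enlarging $\mathcal O$, the completed local ring of $\Lambda_L$ thus maps onto that of $R_{L,0}$, which maps onto that of $\mathbf T_L$. The composite is injective by (U1). ∎

### 4.3 Patching at a point of characteristic $p$

A local homomorphism $z:R_{L,0}\to\mathbf F[[t]]$ is *good* if:

* $r_z$ is absolutely irreducible;
* for each $v\mid p$, the four characters $\xi_{v,i}$ are multiplicatively independent on $D_v\cap G'$;
* $r_z|_{D_v}$ is trivial for each $v\in\Sigma'$.

**Proposition 4.1** *Let $z$ be a good point of $\mathbf T_L$. Let $y\subset\ker z$ be a prime of $R_{L,0}$ at which the inertia groups at $\Sigma'$ act unipotently. Then $y\in\mathrm{Spec}\,\mathbf T_L$.*

**Proof:** Put $K=\mathbf F((t))$, $V=ad\,r_z$ and $d=[L^+:\mathbf Q]$. We localize at $z$ first, and then apply the Taylor-Wiles method with residue field $K$. We enlarge $K$ when necessary.

**First step: the auxiliary places.** Let $\mathbf G$ be the Zariski closure of $r_z(G')$. By the independence of the $\xi_{v,i}$, it contains a maximal torus $\mathcal T$ of $GL_4$. By the conjugacy of maximal tori, each component of $\mathbf G$ contains a coset $w\mathcal T$ with $w$ normalizing $\mathcal T$. As $p\ge5$, such a coset contains regular semisimple elements. These are therefore dense in $\mathbf G$.

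For $\gamma\in G'$, the formula $\ell_\gamma(\phi)=\mathrm{tr}(\phi(\gamma)r_z(\gamma))$ defines a linear form on $H^1(G_{L^+,\Sigma},V(1))$. Suppose that a cocycle $\phi$ is killed by all $\ell_\gamma$ with $r_z(\gamma)$ regular semisimple.

Consider the Zariski closure of the pairs $(\phi(\gamma),r_z(\gamma))$, $\gamma\in G'$, in $V\rtimes GL_4$. The function $\mathrm{tr}(Xg)\,\mathrm{disc}(g)$ vanishes on it. Each of its components maps onto a component of $\mathbf G$, so $\mathrm{tr}(Xg)$ vanishes on it too. Thus the deformation $(1+\epsilon\phi)r_z$ has constant trace on $G'$. By Lemma 4.2 and Carayol's theorem [Ca], it is trivial on $G'$. So $\phi$ comes from $H^1(G_{L^+}/G',K(1)\otimes\delta)$. This group is zero, since $G_{L^+}/G'$ is abelian and acts by a non-trivial character.

We may therefore choose $\gamma_1,\dots,\gamma_q\in G'$, with $r_z(\gamma_i)$ regular semisimple and split over $K$, such that the $\ell_{\gamma_i}$ form a basis of the dual space. These conditions are open in $G_{L(\mu_p)}$. By Chebotarev's theorem, for each $j\ge1$ there is a set $Q_j$ of $q$ split places such that:

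* $q_v\equiv1\bmod p^j$ for $v\in Q_j$;
* $r_z(\mathrm{Frob}_v)$ has distinct eigenvalues $\alpha_{v,1},\dots,\alpha_{v,4}\in K$;
* $H^1(G_{L^+,\Sigma},V(1))\to\bigoplus_{v\in Q_j}H^1(D_v,V(1))$ is injective.

**Second step: the rings.** Let $B$ be a complete local $\mathcal O$-algebra with a map $z$ to $\mathbf F[[t]]$. Write $B_z$ for the completed localization of $B[[t]]$ at the kernel of the surjection $B[[t]]\to\mathbf F[[t]]$. It is flat over $B$, with residue field $K$. The ring $\mathcal W=\mathcal O_z$ is a discrete valuation ring with uniformizer $\varpi$, and $(\Lambda_L)_z$ is a power series ring over $\mathcal W$ in $4d$ variables.

Put $\mathcal R=(R_{L,0})_z$ and $\mathcal R_j=(R_{L,Q_j,0})_z$. By Lemma 3.1(ii), they carry compatible lifts of $r_z$ with full flags. Let $\mathcal R_j^\square$ be obtained by adding $16$ framing variables for each $v\in\Sigma'$. It is an algebra over the ring $R^{loc}$, the completed tensor product over $\mathcal W$ of the lifting rings of the trivial representations of these $D_v$.

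We claim that $\mathcal R_j^\square$ is a quotient of
$$\mathcal P=R^{loc}[[X_1,\dots,X_{4d+4q}]].$$
A relative tangent vector gives a continuous class in $H^1(G_{L^+,\Sigma\cup Q_j},V)$. This class is trivial at $\Sigma'$, and at $v\mid p$ it comes from the Borel subalgebra $\mathfrak b_v$. If the class is zero, the vector moves only the framing variables, by Lemma 3.1(i).

The dual Selmer group vanishes by the first step, and $H^0(G_{L^+},V)=0$. Also $H^2(D_v,\mathfrak b_v)=0$, because no constituent of $\mathfrak b_v$ is $\omega$. The Greenberg-Wiles formula holds over $K$ by passage to the limit from finite coefficients. It bounds the dimension of the Selmer group by
$$10d-6d+4q-16|\Sigma'|,$$
where the terms come from $p$, infinity, $Q_j$ and $\Sigma'$. Adding the framing variables proves the claim.

For $v\in Q_j$, the lift of $r_z|_{D_v}$ to $\mathcal R_j$ is a sum of four tame characters $\psi_{v,i}$. This follows as usual from the tame relation, since $q_v=1$ in $K$ and the $\alpha_{v,i}$ are distinct. Their restrictions to inertia make $\mathcal R_j$ an algebra over $\mathcal W[\Delta_{Q_j}]$.

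**Third step: the modules.** For $v\in Q_j$, the Bernstein operators give four commuting characters $t_{v,i}$ of $L_v^\times$ acting on $H(\zeta,Q_j)$. On the units they give the action of $\Delta_{Q_j}$. By local-global compatibility, they are the roots of the characteristic polynomials on the Weil group at $v$ (cf. [NT, §§3–4]).

Let $H_j(\zeta)$ be the summand of $H(\zeta,Q_j)\otimes\mathcal R_j$ on which $t_{v,i}(\mathrm{Frob}_v)$ lifts $\alpha_{v,i}$ for all $v$ and $i$. On this summand $t_{v,i}=\psi_{v,i}$, by Hensel's lemma and a Vandermonde determinant. It is a direct summand of $H(\zeta,Q_j)\otimes_{\Lambda_L}(\Lambda_L)_z$. The ring $(\Lambda_L)_z[\Delta_{Q_j}]$ is local, because $K$ has characteristic $p$. So $H_j(\zeta)$ is free over it.

The $\Delta_{Q_j}$-coinvariants of $H_j(\zeta)$ are isomorphic to $H(\zeta,\emptyset)\otimes\mathcal R$. To see this, extend the Iwahori-Hecke algebra at $v\in Q_j$ from its centre to $\mathcal R_j$. Since $q_v=1$ in $K$ and the $\alpha_{v,i}$ are distinct, its reduction is $K^{S_4}\rtimes S_4\cong M_{24}(K)$. The spherical idempotent is defined because $24$ is a unit. Both it and the idempotent attached to $(\alpha_{v,i})$ reduce to idempotents of rank one. They are therefore conjugate, and they cut out isomorphic $\mathcal R_j$-modules. In particular, the rank of $H_j(\zeta)$ does not depend on $j$.

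**Fourth step: patching.** Let $\mathcal S$ be the power series ring over $(\Lambda_L)_z$ in the framing variables and $4q$ variables for $\Delta_{Q_j}$. Let $\mathfrak a$ be the ideal generated by these variables. Then
$$\dim\mathcal S=1+4d+4q+16|\Sigma'|.$$
Lift each map $\mathcal S\to\mathcal R_j^\square$ to $\mathcal P$. Fix a non-principal ultrafilter on the indices $j$. Take ultraproducts of the rings, the maps and the modules $H_j(\zeta)\otimes\mathcal R_j^\square$ modulo each power of the maximal ideals, and pass to the inverse limit.

This replaces $\mathcal W$ by a complete discrete valuation ring $\mathcal W^*$, with uniformizer $\varpi$ and with an ultrapower of $K$ as residue field. Each fixed ring $B$ becomes $B^*=B\hat\otimes_{\mathcal W}\mathcal W^*$. We obtain maps $\mathcal S^*\to\mathcal P^*\twoheadrightarrow\mathcal R^*$ whose composite kills $\mathfrak a$. We also obtain $\mathcal P^*$-modules $H_\infty(\zeta)$, finite free over $\mathcal S^*$, such that
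$$H_\infty(\zeta)/\varpi\cong H_\infty(1)/\varpi,\qquad H_\infty(1)/\mathfrak a\cong H(1,\emptyset)\otimes\mathcal R^*\neq0 .$$

The action on $H_\infty(\zeta)$ factors through the quotient $\mathcal P^*_\zeta$ on which generators of tame inertia at $\Sigma'$ have eigenvalues $\zeta$. By [Ta, Proposition 3.1], as used in the proof of [Ta, Theorem 4.1]:

* for $\zeta\neq1$, $\mathrm{Spec}\,\mathcal P^*_\zeta$ is irreducible of dimension $\dim\mathcal S$;
* all components of $\mathcal P_1^*$ have this dimension and have generic points of characteristic $0$;
* each prime of $\mathcal P_1^*$ minimal over $\varpi$ contains a unique minimal prime.

Taylor works over $\mathcal O$, but these properties pass to $\mathcal W^*$. Indeed, after enlarging $\mathcal O$, the normalization $B$ of any component of these rings, or of their special fibres, has residue field $\mathbf F$. The map $B\to B\hat\otimes_{\mathcal O}\mathcal W^*$ is regular. Its target is thus a normal local ring, and hence a domain.

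By depth, the support of $H_\infty(\zeta)$ is a union of components of $\mathcal P_\zeta^*$. For $\zeta\ne1$ it is everything. Since $\mathcal P_\zeta^*/\varpi=\mathcal P_1^*/\varpi$, the support of $H_\infty(1)$ contains the special fibre of $\mathcal P_1^*$. It is therefore all of $\mathrm{Spec}\,\mathcal P_1^*$.

By flatness there is a prime of $\mathcal R^*$ above $y$. It defines a point of $\mathrm{Spec}\,\mathcal P_1^*$ containing $\mathfrak a$. It thus lies in the support of $H(1,\emptyset)\otimes\mathcal R^*$, and $y\in\mathrm{Spec}\,\mathbf T_L$. ∎

### 4.4 Passing from one component to another

**Theorem 4.1** *Every irreducible component of $X(R_F)$ is finite over $\Lambda_F$, and maps into $\mathrm{Spec}\,\mathbf T_L$ for every admissible $L$.*

**Proof:** Call a component $Y$ *automorphic* if its generic point is irreducible and it maps into $\mathrm{Spec}\,\mathbf T_L$ for some admissible $L$.

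Such a $Y$ is finite over $\Lambda_F$, by Lemma 3.2. By Theorem 1.1(ii) it maps onto $\mathrm{Spec}\,\Lambda_F$, so its irreducible arithmetic points are dense. These points are automorphic over $L$, hence over $F$, and hence over every admissible field. So $Y$ satisfies the conclusion of the theorem.

By Lemma 4.3, a component through $y_0$ is automorphic. Suppose that some component is not. By Theorem 1.1(ii), there are components $Y_1$ and $Y_2$ with $\dim(Y_1\cap Y_2)\ge4f$, such that $Y_1$ is automorphic and $Y_2$ is not.

In $Y_1\cap Y_2$ impose $\varpi=0$. At each of the at most $2s$ places of $F$ above $\Sigma\setminus\{p\}$, require also that the characteristic polynomial of a Frobenius lift be the residual one. Let $Y_3$ be a component of largest dimension of the resulting set. It is finite over $\Lambda_F$, and
$$\dim Y_3\ge4f-1-8s>3f+1 .$$

Let $v$ be the place of $F^+$ above $p$. The locus in $\mathrm{Spec}\,\Lambda_F/\varpi$ where the weight is trivial on a given closed subgroup of $(1+p\mathcal O_v)^4$ of rank $f-1$ has dimension $3f+1$. It therefore meets $Y_3$ in a proper closed subset. We apply this twice.

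First, a relation $\prod_i\xi_{v,i}^{a_i}=1$ on $D_v\cap G_{F(\mu_{p^\infty})}$ puts the weight in such a locus, because the units of norm $1$ have rank $f-1$. There are countably many possible relations.

Second, suppose that $r_y=\sigma\oplus\sigma'$ is reducible at a point of $Y_3$. The character $\langle\det\sigma\rangle$ has torsion-free image, so it is unramified outside $p$ and kills the global units. We have $\sigma'\cong\sigma^{c\vee}\chi^{-3}$. Hence $\langle\det\sigma/\det\sigma'\rangle|_{D_v}$ kills the units of $F^+$. This character is a product of two of the $\langle\xi_{v,i}\rangle$ divided by the other two. The units of the abelian field $F^+$ have $p$-adic rank $f-1$, by Brumer's theorem. So the weight again lies in such a locus.

A complete local domain of characteristic $p$ and positive dimension has a prime of dimension one outside any countable family of proper closed subsets [Th1, Lemma 1.9]. Normalizing the quotient by such a prime gives a point $z$ of $Y_3$ with values in $\mathbf F[[t]]$, which satisfies the first two conditions for being good.

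At the places above $\Sigma\setminus\{p\}$, the representation $r_z$ has finite local image. Indeed the characteristic is $p$, an open subgroup of inertia acts unipotently through $\mathbf Z_p$, and the Frobenius eigenvalues lie in $\bar{\mathbf F}_p$. Choose an admissible $L$ which kills these local images.

Then $z$ restricts to a good point. It lies in $\mathrm{Spec}\,\mathbf T_L$, because $z\in Y_1$. Proposition 4.1 applies to the image of the generic point of $Y_2$. That generic point is irreducible, since $z$ is. So $Y_2$ is automorphic, a contradiction. ∎

## 5 Proof of Theorem 3.1

### 5.1 The ring $\mathcal C$ is the Hecke algebra

By Theorem 4.1 and Lemma 3.2, $\mathrm{Spec}\,\mathcal C=X(R_{\mathbf Q})$ is finite over $\Lambda$. Since $e=3=\dim\Lambda$, Theorem 1.1 shows that $\mathcal C$ is zero or Cohen-Macaulay of dimension $3$. It is therefore finite free over $\Lambda$.

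**Fact 1.** *Every arithmetic point $y$ of $\mathcal C$ is irreducible, and $r_y$ comes from a cuspidal representation of $GL_4/\mathbf Q$. Moreover, $\mathcal C$ is unramified over $\Lambda$ at $y$.*

**Proof:** The multiplier at $y$ has exponent $h_1$. If $h_1$ is odd, the twisting character in $r_y^\dagger$ is algebraic.

If $h_1$ is even, we modify the restriction map. Take an algebraic character $\psi_1$ of $G_{K_0}$ of type $(1,0)$, unramified outside $p$, and multiply $\psi$ by $\langle\psi_1/\psi_1^c\rangle^{1/2}$. This changes neither $\bar\psi$ nor $\psi\psi^c$, and it makes the twisting character algebraic.

In both cases, Theorem 4.1 shows that $y$ restricts to an arithmetic point of $\mathbf T_L$. So $r_y$ is pure. If it were reducible, it would be $\sigma\oplus\sigma\eta'$ with $\eta'=\nu/\det\sigma$. Since the Hodge-Tate weights are distinct, $\eta'$ would be a non-zero power of $\chi$ times a character of finite order. This contradicts purity.

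So $r_y$ is irreducible, and it stays irreducible on $G_L$ by Lemma 3.2. Solvable descent, from $L$ to $F$ and then to $\mathbf Q$, gives its automorphy.

By Lemma 4.3, a relative tangent vector at $y$ gives a deformation of $r_y$ which is trivial on $G_L$. It is then trivial on $G_{\mathbf Q}$, because the coefficients have characteristic $0$. The vector is zero by Lemma 3.1(i). ∎

It follows that $\mathcal C$ is reduced, since it is free over $\Lambda$ and has an étale fibre. Its points of regular weight are dense.

**Fact 2.** *For every $U$, the algebra $\mathbf T$ is a quotient of $\mathcal C$. For $U$ small enough, it is equal to $\mathcal C$.*

**Proof:** By (S1) and Lemma 3.1, there is a surjection $R_{\mathbf Q,0}\to\mathbf T$. Each $r_\pi$ is pure, and hence irreducible by the argument just given. So each $\pi$ defines a point of $\mathrm{Spec}\,\mathcal C$, by Theorem 1.1(i). Thus $\mathfrak d$ maps to zero in $\mathbf T$.

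Conversely, let $y$ be a point of $\mathcal C$ of regular weight. By Fact 1, (S2) and (S1), it comes from an ordinary cuspidal $\pi_y$ which is unramified outside $Np$.

Let $\ell\mid N$. As in 4.1, one open subgroup of $I_\ell$ acts unipotently in all the $r_y$. So the parameters of the $\pi_{y,\ell}$ have only finitely many restrictions to inertia. By the local correspondence [GaT], the $\pi_{y,\ell}$ lie in finitely many Bernstein components. They therefore all have non-zero vectors fixed by one open compact subgroup. These subgroups define $U_0$.

For $U\subset U_0$, the kernel of $\mathcal C\to\mathbf T$ vanishes at a dense set of points. It is zero because $\mathcal C$ is reduced. ∎

The Hecke operators generate a dense subring of $R_{\mathbf Q,0}$, by Lemma 3.1(i) and Chebotarev's theorem. Hence the quotient in 2.3 is $\mathbf T\otimes_{R_{\mathbf Q,0},\lambda}A$, and
$$Eis_A=\lambda\big(\ker(R_{\mathbf Q,0}\to\mathbf T)\big)A .$$
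By Fact 2, this ideal contains $\lambda(\mathfrak d)A$, with equality when $U\subset U_0$. Proposition 3.2 now gives (i) and (ii).

If $\lambda(\det M)$ vanished at a point as in (iii), that point would be a reducible arithmetic point of $\mathcal C$. This contradicts Fact 1, and the proof of Theorem 3.1 is complete. ∎

### 5.2 Consequences

**Corollary 5.1** *Let $U\subset U_0$.*

*(i) Let $A$ be a normal domain with a point as in Theorem 3.1(iii). Then $Sel_A^*$ is torsion, and $Eis_A$ is its characteristic ideal.*

*(ii) If $Sel_{\mathbf F}$ has dimension one, then $Sel_A\cong(A/Eis_A)^*$.*

*(iii) The group $Sel_{\mathbf F}$ is non-zero if and only if the Klingen Eisenstein series is congruent to an ordinary cusp form of regular weight. In that case there is such a form in every regular weight.*

**Proof:** A torsion module with a square presentation over a normal domain has the determinant as a generator of its characteristic ideal. This gives (i). We have $Sel_A^*\otimes\mathbf F=Sel_{\mathbf F}^*$ by Proposition 3.2, and a cyclic module is determined by its Fitting ideal. This gives (ii). Finally, $\mathbf T\neq0$ if and only if $Sel_{\mathbf F}\neq0$, and $\mathbf T$ is free over $\Lambda$. This gives (iii). ∎

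Assertion (ii) is the second part of [U, Conjecture 3.4].

**Remarks:** a) Urban defines his ideal with the local component $\mathbf h$ of the cohomological Hecke algebra, replacing $\mathbf T\otimes A$ by $\mathbf h\otimes A$ modulo $A$-torsion. For $U\subset U_0$, the free $\Lambda$-algebra $\mathbf T$ is the torsion-free quotient of $\mathbf h$, by the control theorem ([TU]; [U, Corollaries 2.2–2.4]). So the two definitions agree for $A=\mathbf I[[S]]$, and for every domain $A$ whose generic point lies outside the support of the $\Lambda$-torsion of $\mathbf h$. For any domain $A$, his ideal is contained in ours, since $\mathbf T\otimes A$ is torsion-free. The new inclusion $Eis_A\subset\mathrm{Fitt}_A(Sel_A^*)$ therefore always holds for his definition.

b) If $\eta$ is odd, then $\bar\nu$ is even. So $\mathbf T=0$ by (S1), and $Eis_A=A$. On the other hand, the Greenberg-Wiles formula shows that $Sel_{\mathbf F}\neq0$ once $N$ is divisible by enough primes $\ell\equiv1\bmod p$ with $\bar r|_{D_\ell}$ trivial. So Conjecture 0.1 fails in general for odd $\eta$.

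## References

[ANT] P. Allen, J. Newton, J. Thorne, *Automorphy lifting for residually reducible l-adic Galois representations, II*, Compos. Math. 156 (2020).

[BBK] T. Berger, J. Brown, K. Klosin, *Klingen Eisenstein series congruences and modularity*, arXiv:2501.10327.

[BC] J. Bellaïche, G. Chenevier, *Families of Galois representations and Selmer groups*, Astérisque 324 (2009).

[BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. 179 (2014).

[Ca] H. Carayol, *Formes modulaires et représentations galoisiennes à valeurs dans un anneau local complet*, Contemp. Math. 165 (1994).

[CHT] L. Clozel, M. Harris, R. Taylor, *Automorphy for some l-adic lifts of automorphic mod l Galois representations*, Publ. Math. IHÉS 108 (2008).

[DT] A. Dotto, J. Thorne, *On the modularity of residually reducible Galois representations of rank 2*, arXiv:2610.41764.

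[GaT] W. T. Gan, S. Takeda, *The local Langlands conjecture for GSp(4)*, Ann. of Math. 173 (2011).

[Ge] D. Geraghty, *Modularity lifting theorems for ordinary Galois representations*, Math. Ann. 373 (2019).

[GeT] T. Gee, O. Taïbi, *Arthur's multiplicity formula for GSp₄ and restriction to Sp₄*, J. Éc. polytech. Math. 6 (2019).

[HP] M.-L. Hsieh, B. Palvannan, *On the congruence ideal associated to p-adic families of Yoshida lifts*, arXiv:2505.09975.

[KRV] D. Kundu, J. Ray, S. Vigni, *Euler systems and the symmetric square of a Hida family*, arXiv:2607.12679.

[La] J.-P. Labesse, *Changement de base CM et séries discrètes*, in On the stabilization of the trace formula, International Press (2011).

[LM] V. Lakshmibai, P. Magyar, *Degeneracy schemes and Schubert varieties*, arXiv:alg-geom/9709018; Int. Math. Res. Not. (1998).

[LZ] D. Loeffler, S. Zerbes, *Iwasawa theory for the symmetric square of a modular form*, J. reine angew. Math. 752 (2019).

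[Mo] C. P. Mok, *Galois representations attached to automorphic forms on GL₂ over CM fields*, Compos. Math. 150 (2014).

[NT] J. Newton, J. Thorne, *Adjoint Selmer groups of automorphic Galois representations of unitary type*, J. Eur. Math. Soc. 25 (2023).

[Pa] L. Pan, *The Fontaine-Mazur conjecture in the residually reducible case*, J. Amer. Math. Soc. 35 (2022).

[Ra] D. Ramakrishnan, *Modularity of the Rankin-Selberg L-series, and multiplicity one for SL(2)*, Ann. of Math. 152 (2000).

[SGA2] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux*, North-Holland (1968).

[SU] C. Skinner, E. Urban, *The Iwasawa main conjectures for GL₂*, Invent. Math. 195 (2014).

[SW] C. Skinner, A. Wiles, *Residually reducible representations and modular forms*, Publ. Math. IHÉS 89 (1999).

[Ta] R. Taylor, *Automorphy for some l-adic lifts of automorphic mod l Galois representations, II*, Publ. Math. IHÉS 108 (2008).

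[Th1] J. Thorne, *Automorphy lifting for residually reducible l-adic Galois representations*, J. Amer. Math. Soc. 28 (2015).

[Th2] J. Thorne, *On the vanishing of adjoint Bloch-Kato Selmer groups of irreducible automorphic Galois representations*, Pure Appl. Math. Q. 18 (2022); arXiv:2207.04925.

[TU] J. Tilouine, E. Urban, *Several-variable p-adic families of Siegel-Hilbert cusp eigensystems and their Galois representations*, Ann. Sci. ÉNS 32 (1999).

[U] E. Urban, *Selmer groups and the Eisenstein-Klingen ideal*, arXiv:math/9803171, whose numbering we follow; Duke Math. J. 106 (2001).

[U2] E. Urban, *Sur les représentations p-adiques associées aux représentations cuspidales de GSp₄/Q*, Astérisque 302 (2005).

[U3] E. Urban, *Groupes de Selmer et fonctions L p-adiques pour les représentations modulaires adjointes*, manuscript (2006).

[We] R. Weissauer, *Four dimensional Galois representations*, Astérisque 302 (2005).

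[WWE] P. Wake, C. Wang-Erickson, *Pseudo-modularity and Iwasawa theory*, Amer. J. Math. 140 (2018).
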